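\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\GSpin}{\operatorname{GSpin}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tg}{\tilde{g}}
\newcommand{\ti}{\tilde{\iota}}
\newcommand{\tru}{\bigtriangleup}
\newcommand{\trd}{\bigtriangledown}
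\newtheorem{df}{Definition}[section]
\newtheorem{thm}[df]{Theorem}
\newtheorem{prop}[df]{Proposition}
\newtheorem{lem}[df]{Lemma}
\numberwithin{equation}{section}

\title{On the Shimura--Waldspurger Correspondence for Quaternionic Unitary Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the local Langlands correspondence, with character identities, for the metaplectic double covers of the non-split inner forms of $p$-adic symplectic groups. We also prove multiplicity formulas, which include a classification of the automorphic forms of half-integral weight on Shimura curves.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The doubling method \cite{GPSR87} attaches local factors to representations of classical groups \cite{LR05}, of metaplectic groups \cite{Gan12}, and of quaternionic unitary groups \cite{Kak20}. These factors are meant to be the factors of a Langlands parameter. For the metaplectic cover of $\Sp_{2n}$, the parameter is given by the correspondence of Shimura \cite{Shi73} and Waldspurger \cite{Wal91}, which was extended to all $n$ by Adams--Barbasch \cite{AB98}, Gan--Savin \cite{GS12} and Gan--Ichino \cite{GI18}. The associated theory of endoscopy is due to Adams \cite{Ada98}, Renard \cite{Ren99}, Li \cite{Li11,Li19} and Luo \cite{Luo20a}. All these works on the correspondence rest on the Weil representation.

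Let $D$ be a division quaternion algebra, and let $G$ be the isometry group of an $n$-dimensional hermitian space over $D$. This inner form of $\Sp_{2n}$ still has a metaplectic cover $\tG$ \cite{BD01}, but $\tG$ has no Weil representation. Moreover $G$ is neither quasi-split, as is assumed in Weissman's construction of $L$-groups \cite{Wei18}, nor an extended pure inner form of $\Sp_{2n}$ as considered in \cite{SZ25}. (For depth zero representations of tame covers, see \cite{LZ26}.) As far as we know, no Shimura correspondence has been established for $\tG$, even for $n=1$. In this paper we construct it.

Our results are as follows. Over a local or global field, we choose a genuine character $\chi$ of the Siegel Levi subgroup of the doubled group. Its square determines a character $\omega$ of the multiplicative group, and it turns out that
\[
\omega(-1)=-1 \quad\text{exactly at the places where $D$ is not split.}
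\]
\begin{itemize}
\item Over any $p$-adic field, including $p=2$, and for any $n$, the irreducible genuine representations of $\tG$ are in bijection with the pairs $(\phi,\eta)$. Here $\phi:W_F\times\SL_2(\C)\to\GSp_{2n}(\C)$ has similitude character $\omega$ and no irreducible summand of odd dimension, and $\eta$ is a character of its component group. The bijection is characterized by character identities (Theorem \ref{main}).
\item For $n=1$ and over any number field, the genuine automorphic spectrum is multiplicity free. It is described by the cuspidal representations of $\GL_2$ with central character $\omega$ that are square integrable wherever $D$ is not split (Theorem \ref{curves}).
\item For any $n$ and a totally definite $G$ over a totally real field other than $\Q$, every genuine automorphic representation has a weak transfer to $\GL_{2n}$. A multiplicity formula holds for the generic parameters that are discrete wherever $D$ is not split (Theorem \ref{mult}).
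\end{itemize}
Since $\omega$ is not a square, it cannot be removed by twisting. Thus the partners of the genuine representations of $\tG$ are not representations of $\SO_{2n+1}$. They are representations of $\GSpin_{2n+1}$ that are genuine on $\operatorname{Spin}_{2n+1}$. For $n\ge2$ we do not treat indefinite groups over number fields, nor the multiplicities of the remaining parameters.

The main idea is to replace the character of the Weil representation by the kernel of the doubling zeta integral. In the split case the two agree, which is essentially the formula of Howe, Maktouf and Thomas (see \cite{Tho08}). But the kernel makes sense for every $D$, and we show that it is a transfer factor. Doubling integrals for more general covers are studied in \cite{Cai23}. We then pass from global to local results by the method of Deligne--Kazhdan--Vign\'eras \cite{DKV84}, comparing directly with the twisted trace formula of $\GL_{2n}$.

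The paper is arranged as follows. In \S\ref{cov} and \S\ref{dbl}, we introduce the covers and construct the transfer factors. In \S\ref{stab}, we recall the results on linear groups that we use. (For the status of \cite{Art13}, see \cite{AGIKMS,HD26}.) The main theorem is stated in \S\ref{sm} and proved in \S\ref{prf}, apart from a calculation for compact real groups, which is done in \S\ref{calc}. In \S\ref{app}, we deduce the global theorems.

\section{Metaplectic covers of quaternionic unitary groups}\label{cov}

\subsection{Hermitian spaces and conjugacy classes}\label{classes}
Let $F$ be a local field of characteristic zero or a number field, and let $D$ be a quaternion algebra over $F$, possibly split. Let $(V,h)$ be a non-degenerate hermitian space of dimension $n$ over $D$, with isometry group $G=G(V)$ and Lie algebra $\g=\g(V)$. For an endomorphism $x$ of $V$, we write $N(x)$, $P_x$ and $x^\dagger$ for its reduced norm, reduced characteristic polynomial and adjoint. If $D$ is split, we fix $D\cong \operatorname{M}_2(F)$. Then $G$ is the group of a symplectic space $(V^\natural,h^\natural)$ of dimension $2n$. For local $F$, let $\inv(D)=\pm1$ be the invariant of $D$, and put
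\[
e(k)=\inv(D)^{k(k+1)/2}.
\]

Let $\cP_n$ be the set of monic separable polynomials $P$ of degree $2n$ that are reciprocal, that is, $T^{2n}P(T^{-1})=P(T)$. We call $g\in G$ \emph{regular} if $P_g\in\cP_n$. For $P\in \cP_n$, the algebra $K=F[T]/(P)$ has the involution $T\mapsto T^{-1}$. Let $K_0$ be the fixed algebra and $K^1$ the torus of elements of norm one. For local $F$, let $\sgn_K$ be the character of $K_0^\times$ given by the product of the quadratic characters of the factors of $K/K_0$. We call $P$ \emph{elliptic} if all its irreducible factors are reciprocal, and then $\ell(P)$ denotes their number.

A polynomial $P\in\cP_n$ comes from an isometry $g$ of some hermitian space if and only if $K$ splits $D$. In this case the $D\otimes K$-module $V$ is unique, the centralizer of $g$ is $K^1$, and the $g$-invariant non-degenerate hermitian forms are the $h(\lambda\,\cdot,\cdot)$ with $\lambda\in K_0^\times$. Thus the isomorphism classes of pairs $(h,g)$ form a torsor under $K_0^\times/N_{K/K_0}K^\times$. This describes the regular conjugacy classes, because a hermitian space is determined by its dimension and by its signatures at the real places where $D$ is not split.

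\subsection{The covers}\label{covers}
The central extensions by $K_2$ of a simply connected absolutely simple group have no automorphisms, and they are classified by an integer \cite[Theorem 4.7]{BD01}. We take the extension of $G$ with invariant $1$. For local $F$, the Hilbert symbol gives a double cover of $G(F)$, which is the usual metaplectic group if $D$ is split. As in \cite{Li11}, we push it out to $\mu_8$ and denote the result by $\tG$. This does not change the genuine representations. Over a number field we obtain $\tG(\A)$, with a canonical splitting over the rational points. The covers split uniquely over unipotent subgroups. If $V=V'\perp V''$, then $\tG(V')$ and $\tG(V'')$ are commuting subgroups of $\tG$.

Let $\iota_{V''}\in G$ act by $1$ on $V'$ and by $-1$ on $V''$. For local $F$, we fix lifts $\ti_{V''}\in\tG(V'')$ with square $1$ as follows. If $D$ is split, we fix an additive character $\psi$, and take the element that acts as the parity operator on the Weil representation $\Omega_\psi$ of $\tG(V'')$. Suppose that $D$ is not split, and that $V$ is definite if $F=\R$. Then all non-degenerate lines $L$ are conjugate, and the centralizer of $\iota_L$ commutes with its lifts. So there are two conjugation equivariant families $\{\ti_L\}$ with $\ti_L^2=1$, and they differ by a sign. We fix one and call it the \emph{orientation}. We put $\ti_{V''}=\prod\ti_{L_i}$ for $V''=L_1\perp\dots\perp L_{n''}$. This element is central in $\tG(V'')$, so it does not depend on the decomposition.

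Test functions on covers are anti-genuine. \emph{Characters and orbital integrals are always multiplied by the square root of the absolute value of the Weyl discriminant}. We identify a representation with its character. We use the standard harmonic analysis on $p$-adic covers:
\begin{itemize}
\item the regularity of characters, the classification of tempered representations by induction from discrete series, the commuting algebra theorem, and the elliptic orthogonality relations \cite{Li12,Luo20b};
\item Casselman's criterion and the Langlands classification \cite{BJ13};
\item the formula for the character at contracting elements in terms of Jacquet modules \cite{Cas77}, whose proof applies to covers without change.
\end{itemize}

\subsection{A global argument}\label{globz}
For a quaternion algebra over a number field $\F$, we denote by $\Sigma$ the set of places where it is not split. The choices at the other places are taken to be unramified almost everywhere.

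Any $p$-adic field $F$ is a completion $\F_{v_0}$ of a totally real field $\F$ of odd degree at least $3$. There is then a quaternion algebra over $\F$ with $\Sigma=\{v_0\}\cup\{v\mid\infty\}$. We always globalize a $p$-adic division algebra in this way. Any hermitian space over it can be globalized with arbitrary signatures. We use the following lemma to carry identities from the split case to the non-split case.

\begin{lem}\label{rigid}
Let $Z$ be a non-empty open subvariety of an affine space over $\F$. Let $a_v:Z(\F_v)\to\C^\times$ be continuous for $v\in\Sigma$ and constant for $v\notin\Sigma$. Suppose that, for each $z\in Z(\F)$, almost all $a_v(z)$ are $1$ and $\prod_va_v(z)=1$. Then every $a_v$ is constant.
\end{lem}

\begin{proof}
The function $\prod_{v\in\Sigma}a_v$ is constant on the dense subset $Z(\F)$ of $\prod_{v\in\Sigma}Z(\F_v)$. So it is constant, and we may vary one place at a time.
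\end{proof}

\section{The doubling kernel and transfer factors}\label{dbl}

\subsection{Characters of the Siegel Levi subgroup}
Let $G^\Box$ be the isometry group of $(V\times V,h\oplus-h)$, and put $V^\tru=\{(v,v)\}$ and $V^\trd=\{(v,-v)\}$. The stabilizers of these subspaces have unipotent radicals $U^\tru,U^\trd$ and a common Levi subgroup $M=\GL(V^\tru)=\GL(V)$.

The restriction of the $K_2$-extension of $G^\Box$ to $M^1=\SL(V)$ has invariant $2$. Hence it is the push-out of the extension with invariant $1$ under multiplication by $2$. This gives a canonical splitting $\varsigma$ of the double cover over $M^1(F)$, which is normalized by $M(F)$. Over a number field $\F$, the product $\prod_v\varsigma_v$ agrees on $M^1(\F)$ with the rational splitting. By a \emph{doubling character} we mean a genuine unitary character of $\widetilde M$ that is trivial on $\varsigma(M^1)$.

\begin{lem}\label{chi}
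Doubling characters exist over every local field. Over a number field there is an automorphic one, with any prescribed component at one finite place.
\end{lem}

\begin{proof}
Write $[\tilde x,\tilde y]=a(x,y)\varsigma([x,y])$ for $x,y\in M$. If $D$ is split then $a=1$, since the Schr\"odinger model provides a doubling character. The functions $a$ satisfy the product formula. By Lemma \ref{rigid}, $a=1$ in all cases, so $\widetilde M/\varsigma(M^1)$ is abelian. Globally, the quotient of $\widetilde M(\A)$ by the closed subgroup $M(\F)\varsigma(M^1(\A))$ is therefore an abelian extension by $\mu_8$ of
\[
N(M(\A))/N(M(\F))=\A^\times/\F^\times.
\]
It has a genuine unitary character. We can adjust one component by a Hecke character, because $\F_v^\times$ is closed in $\A^\times/\F^\times$.
\end{proof}

We fix a doubling character $\chi$, and use its restrictions for the subspaces of $V$. We define $\omega$ by
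\[
\chi(\tilde m)^2=\omega(N(m))\,(-1,N(m))
\]
for $\tilde m$ in the double cover. Globally, this defines a Hecke character. Locally, it defines a character of $F^\times$, except when $F=\R$ and $D$ is not split. In that case we set $\omega(-1)=-1$. Proposition \ref{odd} shows that this is consistent with the global definition.

\subsection{The doubling kernel}
If $g\in G$ and $1+g$ is invertible, then $(g,1)\in U^\trd MU^\tru$, with $M$-component $(1+g)/2$. Write $(\tg,1)=u^\trd\tilde mu^\tru$, and put
\[
\Lambda(\tg)=\chi(\tilde m).
\]
This is the phase of the doubling kernel given by the big cell. It is genuine and continuous, and $\Lambda(1)=1$. It is conjugation invariant, because $(x,x)\in M$ for $x\in G$. It is multiplicative for orthogonal sums. Over a number field, $\prod_v\Lambda_v=1$ on rational elements.

Let $c(X)=(1+X)(1-X)^{-1}$ be the Cayley transform. If $X\in\g$, and $X$ and $1-X$ are invertible, we put
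\[
\rho(X)=\Lambda(\tg\ti_V)/\Lambda(\tg),\qquad g=c(X).
\]

\begin{lem}\label{weil}
Suppose that $D$ is split. Let $\Delta'$ be the phase of $\tr\Omega_\psi^+-\tr\Omega_\psi^-$. There is a character $\mu$ with $\mu^2=\omega$ such that
\[
\Lambda(\tg)=\Delta'(\tg)\,\mu\bigl(N(\tfrac{1+g}{2})\bigr),\qquad \rho(X)=\gamma(q_X)\,\mu(N(X)).
\]
Here $q_X(w)=h^\natural(Xw,w)$, and $\gamma$ is the Weil index for a fixed multiple of $\psi$.
\end{lem}

\begin{proof}
Realize the Weil representation of $\tG^\Box$ on the Weyl symbols of operators on $\Omega_\psi$. Then $(\tg,1)$ acts by composition with $\Omega_\psi(\tg)$. The symbol of the identity is the Dirac measure. It is fixed by $U^\tru$, and $\widetilde M$ acts on it by a positive character times a doubling character $\chi_\psi$, whose square on the double cover is $(-1,N)$. The integral of a symbol is $U^\trd$-invariant, and it is a positive multiple of the trace against the parity operator. Hence $\Delta'(\tg)=\chi_\psi(\tilde m)$. Writing $\chi=\chi_\psi\cdot\mu\circ N$, we get the first formula. The second follows, since the symbol of $\Omega_\psi(\tg)$ is $\tr\Omega_\psi(\tg)$ times the Gaussian of the Cayley form (see \cite{Tho08}, \cite[\S4]{Li11}).
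\end{proof}

\begin{prop}\label{odd}
Over a number field, $\omega_v(-1)=\inv(D_v)$ for every place $v$. In particular, $\omega(-1)=-1$ for a $p$-adic division algebra.
\end{prop}

\begin{proof}
Restricting to a line, we may assume $n=1$. Consider the identity
\[
\rho(t\,bXb^\dagger)=(t,X^2)\,\omega(tN(b))\,\rho(X)\qquad(t\in\F_v^\times,\ b\in D_v^\times).
\]
It holds for $v\notin\Sigma$ by Lemma \ref{weil}, because $q_X$ is a binary form of discriminant $X^2$. It holds at every place for $t=b=1$. By Lemma \ref{rigid} it always holds. Take $j\in D_v^\times$ with $jX=-Xj$, and put $b=j$ and $t=j^{-2}$. Then $t\,bXb^\dagger=X$ and $tN(b)=-1$. So $\omega_v(-1)=(j^2,X^2)=\inv(D_v)$.
\end{proof}

Let $W,W^*\subset V$ be dual totally isotropic subspaces, so that $\GL(W)\subset G(W\oplus W^*)$.

\begin{lem}\label{levi}
Let $F$ be $p$-adic. There is a genuine unitary character $\chi_W$ of $\widetilde{\GL}(W)$ with
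\[
\Lambda(\tilde a)=\chi_W(\tilde a)\,\omega\bigl(N_W(\tfrac{1+a}{2})\bigr).
\]
An element of $G(W\oplus W^*)$ that exchanges $W$ and $W^*$ carries $\chi_W$ to $\chi_W\cdot\omega\circ N_W$.
\end{lem}

\begin{proof}
Define $\chi_W$ by the formula when $1+a$ is invertible. If $D$ is split, this is a character, because $\Delta'$ restricts to a character of a Siegel Levi subgroup \cite[\S4]{Li11}. By Lemma \ref{rigid}, we have $\chi_W(\tilde a\tilde b)=\chi_W(\tilde a)\chi_W(\tilde b)$ in general, whenever the three terms are defined. A generically defined homomorphism extends uniquely to the group. The last assertion follows from the invariance of $\Lambda$ and from $N_W(1+a^{-1})=N_W(1+a)/N_W(a)$.
\end{proof}

\subsection{Transfer factors}
Let $g$ be regular. The $g$-stable decompositions $V=V'\perp V''$ correspond to the factorizations of $P_g$ into two reciprocal polynomials. Write $g=(g',g'')$, $n'=\dim V'$, $n''=\dim V''$ and $K''=F[g'']$.

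\begin{df}
We put $\Delta(\tg;V'')=\Lambda(\tg\ti_{V''})\,\Delta_0(g',g'')$, where
\[
\Delta_0(g',g'')=\sgn_{K''}\bigl(P_{g'}(g'')(-g'')^{-n'}P_{g'}(-1)\bigr).
\]
\end{df}

The factor $\Delta_0$ is that of Renard and Li. It depends only on $P_{g'}$ and $P_{g''}$, and it is multiplicative in each. It satisfies
\begin{equation}\label{symm}
\Delta_0(g',g'')=\Delta_0(-g'',-g')
\end{equation}
by the symmetry property in \cite[\S5]{Li11}. If $g=c(X)$, substitution gives
\begin{equation}\label{cayley}
\Delta_0(g',g'')=\sgn_{K''}\bigl((-1)^{n'}P_{X'}(X'')\bigr),\qquad
\Delta(\tg;V'')=\Lambda(\tg)\rho(X'')\Delta_0(g',g'').
\end{equation}

Let $Q$ be a quasi-split quadratic space of dimension $2n''$, and fix a Pfaffian $\Pf$ on $\mathfrak{so}(Q)$. Then $\mathfrak{sp}_{2n'}\times\mathfrak{so}(Q)$ is an endoscopic Lie algebra of $\g$. Let $\Delta_{LS}$ be its Langlands--Shelstad transfer factor, without the discriminant term.

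\begin{prop}\label{LS}
Let $F$ be $p$-adic. There is a constant $a\ne0$ such that
\[
\rho(X'')\Delta_0(c(X'),c(X''))=a\,\omega(\Pf Y'')\,\Delta_{LS}(Y,X)
\]
for all matching $Y=(Y',Y'')$ and $X=(X',X'')$ such that $c(X)$ is defined and regular.
\end{prop}

\begin{proof}
If $D$ is split, over any local field, $\mu(N(X''))/\omega(\Pf Y'')$ is constant. By Lemma \ref{weil}, the assertion is then the descent of Li's transfer factor at the identity \cite[\S7]{Li11}. That result concerns small $X$, but by \eqref{cayley} the ratio of the two sides is invariant under scaling by squares.

Suppose that $D$ is not split. The ratio depends only on $X'$, $X''$ and $p=\Pf Y''$, and $N(X'')$ is a fixed multiple of $p^2$. Globalize $V'$ and $V''$ to spaces with orthonormal bases. We may assume that matching pairs exist. By diagonalizing a skew-hermitian form and approximating, we find a rational element $\diag(x_1,\dots,x_{n''})\in\g(V'')$ whose norm has the required square class at $v_0$. Take the corresponding global quasi-split orthogonal Lie algebra, and let $p_0$ be a corresponding value of the Pfaffian. Consider the family
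\[
X'\in\g(V'),\qquad X''=b\diag(tx_1,x_2,\dots,x_{n''})b^\dagger,\qquad p=tN(b)p_0,
\]
with $b\in\GL(V'')$ and $t\in\GL_1$. A rational member gives a rational $Y$, by the Kostant section. Both sides satisfy the product formula, up to a constant. By Lemma \ref{rigid}, the ratio is constant on this family at $v_0$.

Skew-hermitian forms over $D$ are classified by dimension and discriminant, so every $X''$ occurs in the family. Take $j$ anticommuting with $x_1$, and replace $(b,t)$ by $(b\diag(j^{-1},1,\dots,1),tj^2)$. This fixes $X''$ and changes the sign of $p$. So every triple $(X',X'',p)$ occurs.
\end{proof}

The cocycle property of $\Delta_{LS}$ now gives the following, if $F$ is $p$-adic or $D$ is split:
\begin{equation}\label{cocycle}
\text{twisting the class of $g$ by $\lambda=(\lambda',\lambda'')\in K_0^\times$ multiplies }\frac{\Delta(\tg;V'')}{\Lambda(\tg)}\text{ by }\sgn_{K''}(\lambda'').
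\end{equation}

\section{Stable characters}\label{stab}

In this section $F$ is a local field and $\omega$ is a unitary character of $F^\times$.

\subsection{Parameters}
Let $L_F$ be $W_F$ if $F$ is archimedean and $W_F\times\SL_2(\C)$ otherwise. A \emph{parameter} of rank $n$ is an $L$-parameter $\phi:L_F\to\GSp_{2n}(\C)$ with similitude character $\omega$. It is determined by the underlying representation. An irreducible representation of $L_F$ is \emph{symplectic} if it is itself a parameter. A parameter is \emph{discrete} if it is a sum of inequivalent symplectic representations, and \emph{tempered} if it is bounded on $W_F$. Every parameter has the form
\begin{equation}\label{decomp}
\phi=\phi_0\oplus\bigoplus_{j=1}^k(\tau_j\oplus\tau_j^\vee\omega)
\end{equation}
with $\phi_0$ discrete and the $\tau_j$ irreducible. Let $A_\phi$ be the component group of the centralizer of $\phi$ in $\Sp_{2n}(\C)$. It is the $\Z/2\Z$-vector space on the distinct symplectic summands of $\phi$. For $s\in A_\phi$, let $\phi^s\subset\phi$ be the sum of the summands occurring in $s$, each taken once.

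\subsection{Stable characters of odd spin groups}
Let $H$ be the split group $\GSpin_{2n+1}$. For $P\in\cP_n$, there is a unique stable class $z_P$ in $H(F)$ whose image in $\SO_{2n+1}$ has characteristic polynomial $(T-1)P$ and whose trace in the spin representation is $2^n$. By evaluating at $z_P$, we regard stable class functions with central character $\omega$ as functions on $\cP_n$. Haar measures on the tori $K^1$ give a measure $dP$ on $\cP_n$. On the elliptic set we give $K^1$ volume one, and put
\[
(S,S')=\int_{\text{elliptic}}2^{\ell(P)}S(P)\overline{S'(P)}\,dP.
\]
For $p$-adic $F$ and $n\ge1$, this is twice the elliptic inner product on $H$.

Let $\phi$ be discrete. If $F$ is archimedean, let $S_\phi$ be the sum of the characters in its $L$-packet. If $F$ is $p$-adic, we use the classification of M{\oe}glin \cite{Moe14} (see also \cite[Ch.~XI]{MW16}). The stable projections of the discrete series of $H$ with central character $\omega$ span mutually orthogonal lines, indexed by the discrete parameters. These lines consist of linear combinations of discrete series, the formal degree does not vanish on them, and they span the stable elliptic characters. Let $S_\phi$ be the element of the line of $\phi$ with positive formal degree and
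\begin{equation}\label{norm}
(S_\phi,S_\phi)=|A_\phi|.
\end{equation}
Thus the $S_\phi$ form an orthogonal basis of the Hilbert space defined by $(\ ,\ )$. If $\omega=1$, then $S_\phi$ is the sum over Arthur's packet.

For general $\phi$ we define $S_\phi$ by parabolic induction, and we put $S_0=1$. We identify an irreducible $d$-dimensional $\tau$ with an essentially square integrable representation of $\GL_d(F)$, with character $\Theta_\tau$. The spin trace of an element $(a,z)$ of a Levi subgroup is $\det(1+a)$ times that of $z$. Hence
\begin{equation}\label{Sind}
S_{\tau\oplus\tau^\vee\omega\oplus\phi_1}(P)=\sum_{P=P_aP_{a^{-1}}P_1}\Theta_\tau(a)\,\omega\bigl(\det\tfrac{1+a}{2}\bigr)^{-1}S_{\phi_1}(P_1),
\end{equation}
where $a$ runs over conjugacy classes in $\GL_d(F)$. The spinor norm of $z_P$ is $4^n/P(-1)$. So, for the parameter $\phi\otimes\nu$ with similitude character $\omega\nu^2$, we have
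\begin{equation}\label{Stwist}
S_{\phi\otimes\nu}(P)=\nu(4^{-n}P(-1))^{-1}S_\phi(P).
\end{equation}

\subsection{Twisted characters}\label{tw}
Let $\dagger$ be the symplectic adjoint on $\operatorname{M}_{2n}(F)$ for which $\theta(x)=(x^\dagger)^{-1}$ preserves the standard pinning. Twisted conjugation is $x\mapsto yxy^\dagger$. Let $P(x)$ be the characteristic polynomial of $x\theta(x)$, and call $x$ regular if $P(x)\in\cP_n$. The twisted classes above $P\in\cP_n$ form a torsor under $K_0^\times/N_{K/K_0}K^\times$, over number fields as well. Let $\operatorname{pf}(x)$ be the Pfaffian of $(x+x^\dagger)/2$, so that $\operatorname{pf}(1)=1$ and $\operatorname{pf}(yxy^\dagger)=\det(y)\operatorname{pf}(x)$.

Let $\Pi_\phi$ be the standard module of $\GL_{2n}(F)$ with parameter $\phi$. It has an operator $A$ with $A\Pi_\phi(y)=\omega(\det y)\Pi_\phi(\theta(y))A$, which we normalize to fix a Whittaker functional. The group $H$ is a twisted endoscopic group of $\GL_{2n}\times\GL_1$ with trivial transfer factor. The norm of $(x,1)$ has spin trace $2^n\operatorname{pf}(x)$, as one checks on diagonal elements. So the twisted character identities say that the twisted character of $\Pi_\phi$ is
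\begin{equation}\label{twchar}
C(\phi)\,\omega(\operatorname{pf}x)\,S_\phi(P(x))
\end{equation}
for a constant $C(\phi)$ \cite{Moe14,Mez16}. If $\omega$ is a square, then $C(\phi)=1$ by \cite[Theorem 2.2.1]{Art13}. In general $|C(\phi)|=1$ for tempered $\phi$. Indeed, induction reduces this to discrete $\phi$. Then the square of the elliptic norm of the twisted character is $|A_\phi|$ times a constant independent of $\omega$ \cite[\S7.3]{MW18}, and the case $\omega=1$ determines that constant.

For a test function $\xi$ on $\GL_{2n}(F)$, let $J(P,\xi)$ be the sum of the twisted orbital integrals of $\xi\cdot\omega\circ\operatorname{pf}$ over the classes above $P$. We normalize it so that the Weyl integration formula gives
\[
\tr(\Pi_\phi(\xi)A)=C(\phi)\int S_\phi(P)J(P,\xi)\,dP.
\]
This normalization involves only a power of $|2|$, which disappears globally.

For discrete $\phi$, there is a twisted pseudo-coefficient $\xi_\phi$ \cite[\S7.2]{MW18}. The orbital integral of $\xi_\phi\cdot\omega\circ\operatorname{pf}$ at a regular $x$ is $\overline{S_\phi(P(x))}$ if $P(x)$ is elliptic, and zero otherwise. Among irreducible generic representations, only $\Pi_\phi$ has a non-zero twisted trace on $\xi_\phi$.

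\section{Statement of the main theorem}\label{sm}

\subsection{Definition of the lifts}
We return to the setting of \S\ref{dbl}, with $F$ local. Parameters are taken with respect to the character $\omega$ attached to $\chi$.

\begin{df}
For parameters $\phi',\phi''$ of ranks $n',n''$ with $n'+n''=n$, we put
\[
\Theta_{\phi',\phi''}(\tg)=e(n')e(n'')\sum_{V''}\Delta(\tg;V'')\,S_{\phi'}(P_{g'})\,S_{\phi''}(P_{-g''}),
\]
where $V''$ runs over the $g$-stable non-degenerate subspaces of dimension $n''$. For a parameter $\phi$ of rank $n$ and $s\in A_\phi$, we put $\Theta_\phi^s=\Theta_{\phi-\phi^s,\phi^s}$.
\end{df}

Dually, for a test function $f$ on $\tG$ with orbital integrals $O(\tg,f)$, we put
\[
f^{n',n''}(P',P'')=\sum_g\Delta(\tg;V'')\,O(\tg,f).
\]
The sum is over the regular classes with $P_{g'}=P'$ and $P_{-g''}=P''$. A function $\xi$ on $\GL_{2n'}(F)\times\GL_{2n''}(F)$ is a \emph{transfer} of $f$ if $J((P',P''),\xi)=f^{n',n''}(P',P'')$ whenever $P'(T)P''(-T)$ is separable.

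\subsection{The split case}\label{split}
Suppose that $D$ is split. By Lemma \ref{weil} and \eqref{Stwist}, $\Theta_{\phi',\phi''}$ is Li's lift of the stable character of $\SO_{2n'+1}\times\SO_{2n''+1}$ with parameter $(\phi'\mu^{-1},\phi''\mu^{-1})$. We use the following known results.

First, transfers exist, by \cite{Li11,Li19} and \cite[Corollary 2.1.2]{Art13}. At almost all places of a number field, they are given on spherical Hecke algebras by the Satake isomorphisms \cite{Li11,Luo18,LMW18}.

Second, for $\phi=\phi'\oplus\phi''$ we have
\begin{equation}\label{luo}
\Theta_{\phi',\phi''}=\epsilon(\tfrac12,\phi''\mu^{-1},\psi)\sum_{\eta\in\widehat{A_\phi}}\eta(s)\,\pi(\phi,\eta)
\end{equation}
by \cite{Luo20a,Ren99,Li19}. Here $s$ is the class of the involution that is $-1$ on $\phi''$. For tempered $\phi$, the $\pi(\phi,\eta)$ are the distinct members of the packet attached to $\phi\mu^{-1}$ in \cite{GS12,AB98}. In general they are standard modules.

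\subsection{Main theorem}
Let $F$ be $p$-adic and let $D$ be a division algebra. We call $\phi$ \emph{relevant} if all its irreducible summands have even dimension. An irreducible $\tau$ of dimension $2k$ corresponds to an essentially square integrable representation $\tau^D$ of $\GL(W)$, where $\dim W=k$ \cite{DKV84}. We write $\tau_1\times\dots\times\tau_k\rtimes\pi_0$ for the representation of $\tG$ parabolically induced from $\chi_{W_1}\tau_1^D\otimes\dots\otimes\chi_{W_k}\tau_k^D\otimes\pi_0$.

\begin{thm}[Main]\label{main}
Fix a doubling character and an orientation. There is a bijection $(\phi,\eta)\mapsto\pi(\phi,\eta)$, from the pairs of a relevant parameter $\phi$ of rank $n$ and a character $\eta$ of $A_\phi$ onto the isomorphism classes of irreducible genuine representations of $\tG$, with the following properties.
\begin{enumerate}
\item (discreteness) $\pi(\phi,\eta)$ is square integrable, or tempered, if and only if $\phi$ is discrete, or tempered, respectively.
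\item (character identities)\label{ci} If $\phi$ is tempered and $s\in A_\phi$, then
\[
\Theta_\phi^s=\sum_\eta\eta(s)\,\pi(\phi,\eta).
\]
\item (induction)\label{ind} If $\phi$ is tempered and written as in \eqref{decomp}, then
\[
\tau_1\times\dots\times\tau_k\rtimes\pi(\phi_0,\eta_0)=\bigoplus_{\eta|A_{\phi_0}=\eta_0}\pi(\phi,\eta).
\]
\item (Langlands quotients)\label{lq} Suppose $\phi=\phi_1\oplus\bigoplus_j(\tau_j\oplus\tau_j^\vee\omega)$, where $\phi_1$ is tempered and the exponents of the $\tau_j$ are positive and non-increasing. Then $\pi(\phi,\eta)$ is the Langlands quotient of $\tau_1\times\dots\times\tau_k\rtimes\pi(\phi_1,\eta)$.
\item (central character)\label{cc} If $\phi$ is discrete, then $\ti_V$ acts on $\pi(\phi,\eta)$ by $\eta(-1)$.
\item (dependence on choices)\label{dep} Replacing $\chi$ by $\chi\cdot\nu\circ N$ replaces $\phi$ by $\phi\otimes\nu$. Reversing the orientation multiplies $\eta$ by $s\mapsto(-1)^{\dim\phi^s/2}$.
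\end{enumerate}
The properties \eqref{ci} and \eqref{lq} determine the bijection.
\end{thm}

\section{Proof of the main theorem}\label{prf}

Uniqueness is clear, since \eqref{ci} forces
\begin{equation}\label{defpi}
\pi(\phi,\eta)=|A_\phi|^{-1}\sum_{s\in A_\phi}\eta(s)\,\Theta_\phi^s
\end{equation}
for tempered $\phi$. We take \eqref{defpi} as the definition of a distribution. We have to show that these distributions are exactly the irreducible tempered characters. Except in \S\ref{tf}, $F$ is $p$-adic and $D$ is a division algebra.

\subsection{Formal properties}

\begin{lem}\label{orth}
The $\Theta_{\phi',\phi''}$ with $\phi',\phi''$ discrete form an orthogonal basis of the space of genuine square integrable class functions on the elliptic set. Their squared norms are $|A_{\phi'}||A_{\phi''}|$. The other $\Theta_{\phi',\phi''}$ vanish on the elliptic set.
\end{lem}

\begin{proof}
Let $P$ be elliptic. Its irreducible factors have even degree, so $K$ splits $D$, and there are $2^{\ell(P)}$ classes above $P$. By \eqref{cocycle}, the $2^{\ell(P)}$ functions $\Delta(\,\cdot\,;V'')$ form an orthogonal basis of the genuine functions on these classes. Each has squared norm $2^{\ell(P)}=2^{\ell(P')}2^{\ell(P'')}$. The elliptic inner product is obtained by summing over the classes above $P$ and integrating against $dP$, and locally $dP=dP'\,dP''$. So our Hilbert space is the sum over $(n',n'')$ of the tensor products of the spaces defined by $(\ ,\ )$. Now apply \eqref{norm} and \eqref{Sind}.
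\end{proof}

\begin{lem}\label{induction}
If $\tau$ is irreducible of dimension $2k$, then $\Theta_{\tau\oplus\tau^\vee\omega\oplus\phi',\phi''}=\tau\rtimes\Theta_{\phi',\phi''}$.
\end{lem}

\begin{proof}
Insert \eqref{Sind} in the left hand side. The factors $P_a$ of $P_{g'}$ correspond to the $g$-stable totally isotropic subspaces $W\subset V'$ of dimension $k$. By Lemma \ref{levi}, the contribution of $W\oplus W^*$ to $\Lambda$ cancels the value of $\omega$ in \eqref{Sind} and leaves $\chi_W$. Its contribution to the argument of $\sgn_{K''}$ in $\Delta_0$ is
\[
P_a(g'')P_a(g''^{-1})\,P_a(-1)^2\det(a)^{-2},
\]
which is a norm. Finally $e(m+2k)=(-1)^ke(m)$, and $\Theta_{\tau^D}=(-1)^k\Theta_\tau$. We obtain van Dijk's formula for the right hand side.
\end{proof}

\subsection{Existence of transfer}

\begin{prop}\label{transfer}
Every test function $f$ on $\tG$ has a transfer, for each $(n',n'')$.
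\end{prop}

\begin{proof}
Consider the space of all pairs $(P',P'')$ of monic reciprocal polynomials, separable or not. The function $f^{n',n''}$ has bounded support in it. The functions $J(\,\cdot\,,\xi)$ are stable under multiplication by locally constant functions on it. So we may work in a small compact open neighborhood $\mathcal U$ of a point.

On $\mathcal U$ we factor $P'=P_1'P_2'$ and $P''=P_1''P_2''$, where $P_2'$ is close to a power of $T+1$, $P_2''$ is close to a power of $T-1$, and $P_1'(-1)P_1''(1)\neq0$. Accordingly $V=V_1\perp V_2$ and $g=(c(X_1),-c(X_2))$, with $X_2$ near the nilpotent cone. By Harish-Chandra descent, $\Lambda(\tg\ti_{V_2})O(\tg,f)$ is the orbital integral at $(X_1,X_2)$ of a test function on $\g(V_1)\times\g(V_2)$. By \eqref{symm},
\[
\frac{\Delta(\tg;V'')}{\Lambda(\tg\ti_{V_2})}=
\bigl[\rho(X_1'')\Delta_0(g_1',g_1'')\bigr]\,\bigl[\rho(X_2')\Delta_0(-g_2'',-g_2')\bigr]\,\Delta_0(g_1',g_2'')\,\Delta_0(g_2',g_1'').
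\]

We compute the last two factors. The argument of the sign character in $\Delta_0(g_1',g_2'')$ is close to $P_1'(-1)^2$, so this factor is $1$. For $P$ of degree $2k$, let $d(P)$ be the square class of $(-1)^kP(1)P(-1)$. In $\Delta_0(g_2',g_1'')$ we may replace $P_2'(g_1'')$ by $(1+g_1'')^{\deg P_2'}$. Since $(1+g_1'')^2/g_1''$ is a norm and $P_2'(1)$ is a square, this factor is the Hilbert symbol $(d(P_2'),d(P_1''))$.

Fix the classes $d(P_1'')$ and $d(P_2')$. Let $Q_1,Q_2$ be quasi-split quadratic spaces with these discriminants, of dimensions $\deg P_1''$ and $\deg P_2'$. Apply Proposition \ref{LS} to the two brackets, and then the transfer for Lie algebras \cite{Wal97,Ngo10}. We get a test function $\xi_0$ on
\[
\h=\mathfrak{sp}\times\mathfrak{so}(Q_2)\times\mathfrak{so}(Q_1)\times\mathfrak{sp}\ \ni\ Y=(Y_1',Y_2',Y_1'',Y_2'')
\]
with the following property. For every $Y$ above $(P',P'')\in\mathcal U$, the value $f^{n',n''}(P',P'')$ is $\omega(\Pf Y_2'\Pf Y_1'')$ times the stable orbital integral of $\xi_0$ at $Y$.

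Represent $Q_i$ by a matrix $q_i=-q_i^\dagger$, and put
\[
x'=\diag(1+Y_1',\,q_2(1+Y_2')),\qquad x''=\diag(q_1(1+Y_1''),\,1+Y_2'').
\]
Then $(P(x'),P(x''))=(P',P'')$, and $\operatorname{pf}(x')\operatorname{pf}(x'')$ is a constant times $\Pf Y_2'\Pf Y_1''$. Over $\mathcal U$, twisted conjugation gives an open embedding of
\[
(\GL_{2n'}\times\GL_{2n''})\times_{\Sp\times \operatorname{O}(Q_2)\times \operatorname{O}(Q_1)\times\Sp}\h
\]
into $\GL_{2n'}\times\GL_{2n''}$. Indeed, the factorizations of $P'$ and $P''$ split the corresponding bilinear forms, and on each summand either the alternating part or the symmetric part is non-degenerate. The ratio of the Weyl discriminants is a non-vanishing locally constant function on $\mathcal U$. Hence $\xi_0$ gives a function $\xi$ for which $J(\,\cdot\,,\xi)$ equals $f^{n',n''}$ on the part of $\mathcal U$ with the given discriminants, and vanishes elsewhere. Here the stable classes of $Y$ that differ by the signs of the Pfaffians contribute equally. Summing over the discriminants, we get the proposition.
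\end{proof}

\subsection{Comparison of trace formulas}\label{tf}
Let $D$ be a division algebra over a number field $\F$, with an automorphic doubling character. We consider two cases.
\begin{itemize}
\item[(I)] $\F\ne\Q$ is totally real, and $D$ and $V$ are totally definite. Let $\Sigma_0$ be the set of real places.
\item[(II)] $n=1$. Let $\Sigma_0=\Sigma$.
\end{itemize}
In both cases $G$ is anisotropic and $|\Sigma_0|\ge2$. Only case (I) is used in the proof of Theorem \ref{main}, so we may use that theorem in case (II).

All rational lines $L$ are conjugate, and $\prod_v\ti_{L,v}$ is the rational lift of $\iota_L$ up to a sign. By changing the orientation at one place of $\Sigma_0$ if necessary, we make this sign $+1$. Then $\prod_v\Delta_v=1$ on rational elements.

A \emph{generic parameter} is an isobaric sum $\Phi=\Phi_1\boxplus\dots\boxplus\Phi_r$ of distinct cuspidal representations with $\Phi_i^\vee\omega\cong\Phi_i$, such that $\Phi_v$ is a discrete parameter for $v\in\Sigma_0$. Then every $\Phi_{i,v}$ is a parameter in the sense of \S\ref{stab}, for the following reasons.

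In case (I), a twist of $\Phi_i$ is regular algebraic, and $\omega$ is totally odd. So its Galois representation is symplectic, and the claim follows from local-global compatibility \cite[Theorem 2.1.1]{BLGGT14}. That theorem also shows that $\Phi_{i,v}$ is tempered. In case (II), $\Phi$ is cuspidal. If its central character were not $\omega$, it would be induced from a quadratic extension split at $\Sigma_0$, which contradicts discreteness.

We put $C(\Phi)=\prod_{v\in\Sigma}C(\Phi_v)$. This number has absolute value $1$.

\begin{lem}\label{ttf}
Let $\xi=\otimes\xi_v$ be a test function on $\GL_{2k}(\A)$, with $k\le n$. Suppose that $\xi_v$ is a linear combination of the $\xi_\phi$ for $v\in\Sigma_0$, and has regular support at some finite place. Then
\[
\sum_{P\ \mathrm{elliptic}}\prod_vJ(P,\xi_v)=\sum_\Psi I_\Psi(\xi).
\]
Here $\Psi$ runs over isobaric sums of discrete automorphic representations $\Psi_i\cong\Psi_i^\vee\omega$, and $I_\Psi$ is a multiple of the twisted character of $\Psi$. For a generic parameter with $r$ summands,
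\[
I_\Phi(\xi)=2^{-r}C(\Phi)\prod_v\int S_{\Phi_v}(P)J(P,\xi_v)\,dP.
\]
\end{lem}

\begin{proof}
The function $\xi$ is cuspidal at two places. So the invariant twisted trace formula equates its elliptic terms with its discrete part (\cite[\S7]{Art88}, \cite[Ch.~VI, X]{MW16}), and only regular elliptic terms occur. We use Tamagawa measures, for which $K^1$ has volume $2^{\ell(P)}$. By class field theory, the sequence
\begin{equation}\label{cft}
1\to K_0^\times/NK^\times\to\A_{K_0}^\times/N\A_K^\times\to\{\pm1\}^{\ell(P)}\to1
\end{equation}
is exact. So the terms above $P$ add up to the sum of the adelic $\kappa$-orbital integrals, over the characters $\kappa$ of $\{\pm1\}^{\ell(P)}$. If $P$ is not elliptic at some $v\in\Sigma_0$, they all vanish. Otherwise every $\kappa\ne1$ is non-trivial at $v$, while the orbital integrals of $\xi_v\cdot\omega_v\circ\operatorname{pf}$ are constant above $P$. Hence only $\kappa=1$ contributes.

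On the spectral side, the term of $\Phi$ comes from the twisted Weyl element that preserves each of the $r$ blocks. It acts by $-1$ on the $r$-dimensional split component of the Levi subgroup, which gives the coefficient $2^{-r}$. The $\Phi_i$ are distinct, so Eisenstein series realize $\Phi$ in automorphic forms, with non-zero Whittaker coefficient. By their functional equation, the operator in the trace formula becomes $\varphi(y)\mapsto\omega(\det y)\varphi(\theta(y))$. This preserves the Whittaker coefficient, so it is $\otimes A_v$. Now apply \eqref{twchar}.
\end{proof}

\begin{lem}\label{globalize}
Let $u\notin\Sigma$ be a finite place, and let $\phi_v$, for $v\in\Sigma\cup\{u\}$, be discrete parameters of rank $k\le n$. Suppose that $\Pi_{\phi_u}$ is supercuspidal. Then there is a cuspidal generic parameter with these components.
\end{lem}

\begin{proof}
By weak approximation, there is a rational $P$ that is elliptic, with $S_{\phi_v}(P)\neq0$, at all these places. Take $\xi_v=\xi_{\phi_v}$ there, and take $\xi_v$ with $J(P,\xi_v)\ne0$ elsewhere. Only finitely many polynomials contribute to the left hand side in Lemma \ref{ttf}. Shrink the support at one more finite place, so that it is regular and only $P$ contributes. Then some $I_\Psi(\xi)$ is non-zero. The component $\Psi_u$ is supercuspidal, so $\Psi$ is cuspidal. Its components are therefore generic, and $\Psi_v=\Pi_{\phi_v}$ by \S\ref{tw}.
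\end{proof}

Let $L^2$ be the genuine part of $L^2(G(\F)\backslash\tG(\A))$. The unramified components of its constituents have parameters, by \S\ref{split}. For an isobaric representation $\Psi$ of $\GL_{2n}(\A)$, let $L^2_\Psi$ be the sum of the constituents with parameter $\Psi_v$ for almost all $v$.

\begin{prop}\label{compare}
We have $L^2=\widehat\bigoplus_\Psi L^2_\Psi$. In case (II), only generic parameters occur. For a generic parameter $\Phi$ and $I\subset\{1,\dots,r\}$, put $\Phi_I=\boxplus_{i\in I}\Phi_i$. Then the character of $L^2_\Phi$ is
\begin{equation}\label{key}
2^{-r}\sum_I C(\Phi_{I^c})C(\Phi_I)\bigotimes_v\Theta_{\Phi_{I^c,v},\Phi_{I,v}}.
\end{equation}
\end{prop}

\begin{proof}
Let $S$ be a large finite set of places, and let $u\notin S$. Take $f=\otimes f_v$ spherical outside $S\cup\{u\}$, with $f_u$ of regular support. For $v\in\Sigma_0$ the group $\tG_v$ is compact, and we let $f_v$ be the conjugate of an irreducible character. Transfers exist at all places, by \S\ref{split} and Propositions \ref{transfer} and \ref{real}. At $v\in\Sigma_0$ they can be taken to be combinations of the $\xi_{\phi'}\otimes\xi_{\phi''}$. This follows from Proposition \ref{real} if $v$ is real, and from Theorem \ref{main} and \eqref{cocycle} if $v$ is finite. At $u$ we take them supported where $P'(T)P''(-T)$ is separable.

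\emph{The geometric side.} The trace of $f$ on $L^2$ is $\sum_\gamma 2^{\ell(P_\gamma)}O(\gamma,f)$, over the regular rational classes. Let $P$ be an elliptic polynomial that occurs in $G(\F_v)$ for every $v$. Then $K$ splits $D$. By \S\ref{classes} and weak approximation for $\lambda$, we have $P=P_\gamma$ for a rational $\gamma$. The adelic classes above $P$ are the twists of $\gamma$ by those $\lambda\in\A_{K_0}^\times/N\A_K^\times$ that are trivial at the real places of $\Sigma$. Consider
\[
\sum_{V''}\prod_v\Delta(\tg_v;V_v''),
\]
where the sum is over the rational factorizations of $P$. By \eqref{cocycle}, \eqref{cft} and the product formula, this is $2^{\ell(P)}$ on rational classes and zero on the others. Therefore
\[
\tr(f\mid L^2)=\sum_{n'+n''=n}\ \sum_{P',P''\ \mathrm{elliptic}}\ \prod_vf_v^{n',n''}(P',P'')
=\sum_{n'+n''=n}\ \sum_{\Psi',\Psi''}(I_{\Psi'}\otimes I_{\Psi''})(\xi^{n',n''}),
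\]
where $\xi^{n',n''}$ is the transfer and we have used Lemma \ref{ttf}.

\emph{Separation.} We separate this identity according to the Hecke eigenvalues outside $S\cup\{u\}$. In case (I) the sums are finite. In case (II), every $\Psi$ that contributes is cuspidal because $\omega$ is not a square, and it is then a generic parameter by \S\ref{tw}. In that case both sides are absolutely convergent sums of unitary characters, by \eqref{luo}. We use their linear independence \cite[Lemma 16.1.1]{JL70}, and we separate the archimedean components as well.

By the theorem of Jacquet and Shalika, the eigenvalues of $\Phi$ select the pairs $(\Phi_{I^c},\Phi_I)$. Since $\prod_ve_v(k)=1$, the Weyl integration formula shows that their contribution is \eqref{key} evaluated at $f$.

\emph{The place $u$.} We remove the condition on $f_u$ with regular functions, in the manner of \cite{FK86}. Fix $f_S$. The separated identity has the form
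\[
\sum_{\pi_u}a(\pi_u)\tr\pi_u(f_u)=b\tr\pi_u^0(f_u),
\]
with finitely many $\pi_u$ of each level. Here $\pi^0_u$ is the unramified principal series with parameter $\Phi_u$. It is irreducible: it is unitarily induced in case (I), and its exponent is less than $1/2$ in case (II). If $t$ is a strictly contracting element of the split torus and $\mathcal K$ is a small congruence subgroup, then $\mathcal Kt\mathcal K$ consists of regular elements. By \cite{Cas77}, the two sides therefore have the same Jacquet module along a Borel subgroup. No other irreducible representation has the cuspidal support of $\pi_u^0$, so $a(\pi_u^0)=b$.

For a system of eigenvalues that comes from no $\Psi'\boxplus\Psi''$, the same argument shows that the Jacquet module of the left hand side is zero. If $f_S$ is of positive type, all $a(\pi_u)$ are non-negative. So no constituent unramified outside $S$ has these eigenvalues. Letting $S$ grow, we obtain all the assertions.
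\end{proof}

\subsection{Construction of the representations}
We prove Theorem \ref{main} by induction on $n$, the case $n=0$ being trivial. We call a parameter \emph{elliptic} if it is a sum of two discrete parameters.

\begin{prop}\label{positive}
If $\phi$ is elliptic, then $\pi(\phi,\eta)$ is the character of a non-zero tempered representation of finite length. The $\pi(\phi,\eta)$ with $\phi$ discrete are pairwise distinct irreducible square integrable representations.
\end{prop}

\begin{proof}
Globalize to case (I), with $\Sigma=\{v_0\}\cup\Sigma_0$, by \S\ref{globz} and Lemma \ref{chi}. Write $\phi=\phi_1\oplus\dots\oplus\phi_r$ with $\phi_i$ irreducible, repetitions allowed. Fix a finite place $u\notin\Sigma$. There are infinitely many irreducible symplectic representations of $W_{\F_u}$ in each even dimension. By Lemma \ref{globalize}, there are cuspidal $\Phi_i$ such that $\Phi_{i,v_0}=\phi_i$, the $\Phi_{i,u}$ are supercuspidal and distinct, and the $\Phi_{i,v}$ have no common summand at any real place. Put $\Phi=\boxplus\Phi_i$ and $\phi_I=\bigoplus_{i\in I}\phi_i$.

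We regard the subsets $I$ as the elements of $(\Z/2\Z)^r$. At each $v\neq v_0$, choose a member $\pi_v$ of the packet of $\Phi_v$. By \eqref{luo} and Proposition \ref{real}, its coefficient in $\Theta_{\Phi_{I^c,v},\Phi_{I,v}}$ is a character of $I$. By varying $\pi_u$, we can make the product of these characters equal to any given character $\zeta$. By \eqref{key},
\begin{equation}\label{Bz}
B_\zeta=2^{-r}\sum_I\zeta(I)\,C(\Phi_{I^c})C(\Phi_I)\,\Theta_{\phi_{I^c},\phi_I}
\end{equation}
is the character of an admissible unitary representation of $\tG$, namely the multiplicity space of $\otimes_{v\ne v_0}\pi_v$ in $L^2_\Phi$. The sum $B=\sum_\zeta B_\zeta$ is $C(\Phi)\Theta_{\phi,0}$.

We claim that $B$ is tempered of finite length and that $C(\Phi)=1$. If $\phi$ is not discrete, then $\Theta_{\phi,0}$ is a non-zero tempered representation of finite length, by Lemma \ref{induction} and the induction hypothesis. The claim follows, since $|C(\Phi)|=1$.

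Let $\phi$ be discrete. Then $|B(\tg)|=|S_\phi(P_g)|$. Take a maximal parabolic subgroup with Levi subgroup $M_0$, a strictly contracting central element $a$ of $\widetilde M_0$, and a small compact open subgroup $\mathcal K$ with an Iwahori factorization. Evaluate $B$ on the double coset $\mathcal Ka^k\mathcal K$. By \cite{Cas77}, the trace of $a^k$ on the $(\mathcal K\cap M_0)$-invariants of the normalized Jacquet module of $B$ is bounded by a constant times
\[
\int_{\mathcal K\cap M_0}|D_{M_0}(m)|^{-1/2}\,|S_\phi(P_{a^km})|\,dm,
\]
where $D_{M_0}$ is the Weyl discriminant. This tends to $0$ as $k\to\infty$, by the same theorem on $H$, because $S_\phi$ is a combination of discrete series. So all eigenvalues of $a$ have absolute value less than $1$. By Casselman's criterion, $B$ is a sum of discrete series. The sum is finite by the orthogonality relations, since $B$ has finite elliptic norm.

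To find $C(\Phi)$, we expand
\[
B(\tg)=C(\Phi)\,e(n)\,\Lambda(\tg)\,S_\phi(P_g)
\]
into homogeneous terms on the elliptic set near $1$, where $\Lambda=1$. For a discrete series of a group of semisimple $F$-rank $l$, the term of the zero nilpotent orbit is $(-1)^l$ times a positive multiple of the formal degree \cite{Rog81}. This holds for $\tG$ too, since it follows from the germ expansion of the orbital integrals of a pseudo-coefficient near $1$. The ranks of $G$ and $H$ are $\lfloor n/2\rfloor$ and $n$, and $e(n)(-1)^n=(-1)^{\lfloor n/2\rfloor}$. Hence $C(\Phi)>0$, and the claim is proved.

The same argument for a subspace of $V$ gives $C(\Phi_I)=1$ for all $I$. Embed $A_\phi$ in $(\Z/2\Z)^r$ by choosing one copy of each summand. Then \eqref{Bz} gives
\[
\pi(\phi,\eta)=\sum_{\zeta|A_\phi=\eta}B_\zeta,
\]
which is a subrepresentation of $B$.

Suppose that $\phi$ has $r_0$ summands of multiplicity one and $d$ of multiplicity two. By Lemma \ref{orth}, exactly $2^{r_0}$ of the $\Theta_\phi^s$ are non-zero on the elliptic set. They are orthogonal, with squared norm $2^{r_0+2d}$. Since $|A_\phi|=2^{r_0+d}$, the elliptic norm of $\pi(\phi,\eta)$ is $1$. In particular it is non-zero. For discrete $\phi$, the $\pi(\phi,\eta)$ are sums of discrete series and are orthonormal. So they are irreducible and distinct.
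\end{proof}

\subsection{Exhaustion}
For a relevant tempered $\phi$ as in \eqref{decomp}, Lemma \ref{induction} gives
\begin{equation}\label{indsum}
I(\phi,\eta_0):=\tau_1\times\dots\times\tau_k\rtimes\pi(\phi_0,\eta_0)=\sum_{\eta|A_{\phi_0}=\eta_0}\pi(\phi,\eta).
\end{equation}
Each term on the right is a non-zero representation. Indeed, it is induced from $\pi(\phi_1,\eta)$ for an elliptic $\phi_1\subset\phi$ with $A_{\phi_1}=A_\phi$.

\begin{lem}\label{exhaust}
Every genuine discrete series is of the form $\pi(\phi,\eta)$ with $\phi$ discrete. If $\phi_0$ is discrete, $\tau$ is irreducible and tempered, and $\tau\rtimes\pi(\phi_0,\eta_0)$ is reducible, then $\tau$ is symplectic and does not occur in $\phi_0$.
\end{lem}

\begin{proof}
Let $\beta$ be the discrete series, or the difference of the two constituents of the induced representation. By the orthogonality relations, $\beta$ is non-zero on the elliptic set, and it is orthogonal to every irreducible tempered representation with a different discrete support. By Lemma \ref{orth}, $\beta$ is not orthogonal to some $\Theta_{\phi',\phi''}$ with $\phi',\phi''$ discrete. This function is $\Theta_\phi^s$ for the elliptic parameter $\phi=\phi'\oplus\phi''$. So the discrete support of $\beta$ is that of one of the representations \eqref{indsum} for this $\phi$. For an elliptic parameter, the $\tau_j$ in \eqref{decomp} are symplectic and do not occur in its discrete part. Both assertions follow.
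\end{proof}

We now bound the commuting algebra of $I(\phi,\eta_0)$. By Lemma \ref{levi}, a sign change in the relative Weyl group replaces $\tau_j$ by $\tau_j^\vee\omega$. After conjugation, the stabilizer of the inducing representation is therefore a product of symmetric groups and groups of signed permutations. The latter correspond to the classes $\tau\cong\tau^\vee\omega$.

The commuting algebra is spanned by the normalized intertwining operators of this stabilizer. A reflection acts by a scalar if the corresponding induced representation in corank one is irreducible. This applies to the transpositions, by \cite{DKV84}. By Lemma \ref{exhaust} it also applies to the sign changes, except possibly for symplectic $\tau\not\subset\phi_0$. So the commuting algebra has dimension at most $|A_\phi/A_{\phi_0}|$. This is the number of terms in \eqref{indsum}. Hence these terms are irreducible and distinct.

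By the classification of tempered representations, \eqref{defpi} is thus a bijection from the tempered pairs onto the genuine tempered dual. It satisfies \eqref{ci} and \eqref{ind}, and it matches discrete parameters with discrete series. The Langlands classification extends it by \eqref{lq} to all relevant parameters.

By \eqref{symm} we have $\Theta_{\phi',\phi''}(\tg\ti_V)=\Theta_{\phi'',\phi'}(\tg)$, which gives \eqref{cc}. Replacing $\chi$ by $\chi\cdot\nu\circ N$ multiplies $\Lambda(\tg)$ by $\nu(4^{-n}P_g(-1))$ and $\chi_W$ by $\nu^{-1}\circ N_W$. Reversing the orientation multiplies $\Delta$ by $(-1)^{n''}$. With \eqref{Stwist}, this gives \eqref{dep}. It only remains to do the calculation in the next section.

\section{Calculations}\label{calc}

Let $F=\R$, let $D$ be Hamilton's quaternions, and let $V$ be definite. The Lie group $G^\Box=\Sp(n,n)$ is simply connected, so its cover splits uniquely. By \eqref{Stwist}, we may twist $\chi$ so that it is trivial on $M$. Then $\Lambda=1$ on $G$, $\omega=\sgn$, and $\ti_L=\delta\iota_L$ for a sign $\delta$.

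Let $D_l$ be the representation of $W_\R$ induced from $z\mapsto(z/|z|)^l$. Its determinant is $\sgn^{l+1}$. So the discrete parameters are
\[
\phi=\bigoplus_{i=1}^nD_{2m_i},\qquad 0<m_1<\dots<m_n,\quad m_i\in\Z.
\]
Let $\pi_\phi$ be the representation of the compact group $G=\Sp(n)$ with infinitesimal character $m=(m_i)$. Every irreducible representation is of this form. We declare $\{\pi_\phi\}$ to be the packet of $\phi$, and label its member by the character
\[
\eta_\phi(I)=\prod_{i\in I}\delta(-1)^{m_i+i}\qquad(I\subset\{1,\dots,n\})
\]
of $A_\phi$. Put $\phi_I=\bigoplus_{i\in I}D_{2m_i}$.

\begin{prop}\label{real}
We have $\Theta_{\phi_{I^c},\phi_I}=\eta_\phi(I)\,\pi_\phi$. The conjugate of the character of $\pi_\phi$ has a transfer that is a linear combination of the $\xi_{\phi_{I^c}}\otimes\xi_{\phi_I}$.
\end{prop}

\begin{proof}
Let $g$ have eigenvalues $e^{\pm i\vartheta_j}$ with $\pi>\vartheta_1>\dots>\vartheta_n>0$, and put
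\[
E_m(\vartheta)=\det(2\sin m_i\vartheta_j)_{i,j}.
\]
Weyl's formula in type $C_n$ gives $\pi_\phi(g)=E_m(\vartheta)$. Harish-Chandra's formula in type $B_n$ gives $S_\phi(P_g)=(-1)^{n(n+1)/2}E_m(\vartheta)=e(n)E_m(\vartheta)$.

A subspace $V''$ corresponds to a subset $J$ of the angles. The eigenvalues of $X=c^{-1}(g)$ are $\pm i\tan(\vartheta_j/2)$. So \eqref{cayley} gives
\[
\Delta_0=\prod_{j\in J,\ k\notin J}\sgn(\vartheta_j-\vartheta_k)=(-1)^{\sum_{J}j-n''(n''+1)/2}.
\]
Passing from $g''$ to $-g''$ replaces $\vartheta_j$ by $\pi-\vartheta_j$ and reverses the order. This multiplies $E_{m_I}(\vartheta_J)$ by $(-1)^{n''(n''-1)/2}\prod_{i\in I}(-1)^{m_i+1}$. Hence
\[
e(n')e(n'')\Delta(g;V'')S_{\phi_{I^c}}(P_{g'})S_{\phi_I}(P_{-g''})
=\eta_\phi(I)(-1)^{\sum_Ii+\sum_Jj}E_{m_{I^c}}(\vartheta_{J^c})E_{m_I}(\vartheta_J).
\]
Summing over $J$, we get the first assertion from Laplace's expansion along the rows $I$. Laplace's expansion along the columns $J$ gives
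\[
\Delta(g;V'')E_m(\vartheta)=e(n')e(n'')\sum_{|I|=n''}\eta_\phi(I)S_{\phi_{I^c}}(P_{g'})S_{\phi_I}(P_{-g''}).
\]
All these functions are real, and the polynomials that occur in $G$ are exactly the elliptic ones. So this is the second assertion.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Applications}\label{app}

We use the setting of \S\ref{tf}.

\subsection{The multiplicity formula}
For a generic parameter $\Phi=\Phi_1\boxplus\dots\boxplus\Phi_r$, let $s_{i,v}\in A_{\Phi_v}$ be the class of the involution that is $-1$ on $\Phi_{i,v}$. At a real place of $\Sigma$, only the character $\eta_{\Phi_v}$ of \S\ref{calc} is allowed.

\begin{thm}\label{mult}
In cases (I) and (II), every genuine automorphic representation of $\tG(\A)$ has a weak transfer to an isobaric representation of $\GL_{2n}(\A)$. Let $\Phi$ be a generic parameter that is discrete at all $v\in\Sigma$. Then $L^2_\Phi$ is the multiplicity free sum of the representations $\bigotimes_v\pi(\Phi_v,\eta_v)$ such that
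\[
\prod_v\eta_v(s_{i,v})=\prod_{v\notin\Sigma}\epsilon(\tfrac12,\Phi_{i,v}\mu_v^{-1},\psi_v)\qquad(i=1,\dots,r).
\]
\end{thm}

\begin{proof}
The first assertion is part of Proposition \ref{compare}. We show that $C(\Phi)=1$. This constant depends only on the components at $\Sigma$. By Lemma \ref{globalize}, we may therefore assume that $\Phi$ is cuspidal, and supercuspidal at some $u\notin\Sigma$. Fix members of the packets at all $v\ne u$, and add the multiplicities for the two members at $u$. By \eqref{key}, the sum is $C(\Phi)$. So $C(\Phi)\ge0$, and hence $C(\Phi)=1$.

This applies to every $\Phi_I$ as well. Now insert \eqref{luo}, Theorem \ref{main}\eqref{ci} and Proposition \ref{real} in \eqref{key}. The standard modules that occur in case (II) are irreducible, as their exponents are less than $1/2$. The multiplicity of $\bigotimes_v\pi(\Phi_v,\eta_v)$ is the average of a character of $(\Z/2\Z)^r$, and this character is trivial exactly under the stated conditions.
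\end{proof}

\subsection{Half-integral weight on Shimura curves}

\begin{thm}\label{curves}
Let $D$ be a division quaternion algebra over any number field, and let $G=\SL_1(D)$. Then
\[
L^2=\widehat{\bigoplus_\Phi}\ \bigoplus_\pi\ \pi.
\]
Here $\Phi$ runs over the cuspidal representations of $\GL_2(\A)$ with central character $\omega$ that are square integrable at all $v\in\Sigma$. The representation $\pi$ runs over those $\bigotimes_v\pi(\Phi_v,\eta_v)$ on which $-1\in G(\F)$ acts trivially. In particular, $L^2$ is multiplicity free. If $\Sigma$ contains a finite place, then every such $\Phi$ occurs.
\end{thm}

\begin{proof}
These $\Phi$ are the generic parameters of case (II), and they exhaust $L^2$ by Proposition \ref{compare}. We have $\Theta_{0,\Phi_v}(\tg)=\Theta_{\Phi_v,0}(\tg\ti_V)$, and $\prod_v\ti_{V,v}$ is the rational element $-1$. Since $C(\Phi)=1$, \eqref{key} is the part of $\bigotimes_v\Theta_{\Phi_v,0}$ on which $-1$ acts trivially. At a finite place of $\Sigma$, the packet has two members with opposite central characters, by Theorem \ref{main}\eqref{cc}. This gives the last assertion.
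\end{proof}

For example, let $\F=\Q$ and let $D$ be indefinite. Then, for $k\ge1$, the holomorphic genuine eigenforms of weight $k+\frac12$ on the Shimura curves of $D$ correspond to elliptic newforms of weight $2k$. The nebentypus $\omega$ of these newforms is odd exactly at the primes dividing the discriminant of $D$, and the newforms are supercuspidal at these primes.

\begin{thebibliography}{BLGGT14}
\bibitem[Ada98]{Ada98} J. Adams, \emph{Lifting of characters on orthogonal and metaplectic groups}, Duke Math. J. 92 (1998).
\bibitem[AB98]{AB98} J. Adams and D. Barbasch, \emph{Genuine representations of the metaplectic group}, Compositio Math. 113 (1998).
\bibitem[Art88]{Art88} J. Arthur, \emph{The invariant trace formula II}, J. Amer. Math. Soc. 1 (1988).
\bibitem[Art13]{Art13} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61 (2013).
\bibitem[AGI+]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-packets of classical groups}, arXiv:2410.13504.
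\bibitem[BJ13]{BJ13} D. Ban and C. Jantzen, \emph{The Langlands quotient theorem for finite central extensions of $p$-adic groups}, Glas. Mat. 48 (2013).
\bibitem[BLGGT14]{BLGGT14} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem[BD01]{BD01} J.-L. Brylinski and P. Deligne, \emph{Central extensions of reductive groups by $K_2$}, Publ. Math. IH\'ES 94 (2001).
\bibitem[Cai23]{Cai23} Y. Cai, \emph{Twisted doubling integrals for Brylinski--Deligne extensions of classical groups}, J. Inst. Math. Jussieu 22 (2023).
\bibitem[Cas77]{Cas77} W. Casselman, \emph{Characters and Jacquet modules}, Math. Ann. 230 (1977).
\bibitem[DKV84]{DKV84} P. Deligne, D. Kazhdan and M.-F. Vign\'eras, \emph{Repr\'esentations des alg\`ebres centrales simples $p$-adiques}, Travaux en Cours, Hermann (1984).
\bibitem[FK86]{FK86} Y. Flicker and D. Kazhdan, \emph{Metaplectic correspondence}, Publ. Math. IH\'ES 64 (1986).
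\bibitem[Gan12]{Gan12} W. T. Gan, \emph{Doubling zeta integrals and local factors for metaplectic groups}, Nagoya Math. J. 208 (2012).
\bibitem[GI18]{GI18} W. T. Gan and A. Ichino, \emph{The Shimura--Waldspurger correspondence for $\mathrm{Mp}_{2n}$}, Ann. of Math. 188 (2018).
\bibitem[GS12]{GS12} W. T. Gan and G. Savin, \emph{Representations of metaplectic groups I}, Compos. Math. 148 (2012).
\bibitem[GPSR87]{GPSR87} S. Gelbart, I. Piatetski-Shapiro and S. Rallis, \emph{Explicit constructions of automorphic $L$-functions}, Lecture Notes in Math. 1254 (1987).
\bibitem[HD26]{HD26} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
\bibitem[JL70]{JL70} H. Jacquet and R. Langlands, \emph{Automorphic forms on $\GL(2)$}, Lecture Notes in Math. 114 (1970).
\bibitem[Kak20]{Kak20} H. Kakuhama, \emph{On the local factors of irreducible representations of quaternionic unitary groups}, Manuscripta Math. 163 (2020); arXiv:1804.02669.
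\bibitem[LR05]{LR05} E. Lapid and S. Rallis, \emph{On the local factors of representations of classical groups}, in Automorphic representations, $L$-functions and applications, de Gruyter (2005).
\bibitem[LZ26]{LZ26} N. H. Le and Y. Zhao, \emph{Depth-$0$ supercuspidal $L$-packets of tame covers}, arXiv:2611.17399.
\bibitem[LMW18]{LMW18} B. Lemaire, C. M{\oe}glin and J.-L. Waldspurger, \emph{Le lemme fondamental pour l'endoscopie tordue: r\'eduction aux \'el\'ements unit\'es}, Ann. Sci. \'ENS 51 (2018).
\bibitem[Li11]{Li11} W.-W. Li, \emph{Transfert d'int\'egrales orbitales pour le groupe m\'etaplectique}, Compos. Math. 147 (2011).
\bibitem[Li12]{Li12} W.-W. Li, \emph{La formule des traces pour les rev\^etements de groupes r\'eductifs connexes II}, Ann. Sci. \'ENS 45 (2012).
\bibitem[Li19]{Li19} W.-W. Li, \emph{Spectral transfer for metaplectic groups I}, J. Inst. Math. Jussieu 18 (2019).
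\bibitem[Luo18]{Luo18} C. Luo, \emph{Spherical fundamental lemma for metaplectic groups}, Canad. J. Math. 70 (2018).
\bibitem[Luo20a]{Luo20a} C. Luo, \emph{Endoscopic character identities for metaplectic groups}, J. Reine Angew. Math. 768 (2020).
\bibitem[Luo20b]{Luo20b} C. Luo, \emph{Knapp--Stein dimension theorem for finite central covering groups}, Pacific J. Math. 306 (2020).
\bibitem[Mez16]{Mez16} P. Mezo, \emph{Tempered spectral transfer in the twisted endoscopy of real groups}, J. Inst. Math. Jussieu 15 (2016).
\bibitem[M{\oe}14]{Moe14} C. M{\oe}glin, \emph{Paquets stables des s\'eries discr\`etes accessibles par endoscopie tordue; leur param\`etre de Langlands}, Contemp. Math. 614 (2014).
\bibitem[MW16]{MW16} C. M{\oe}glin and J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue}, Progr. Math. 316--317 (2016).
\bibitem[MW18]{MW18} C. M{\oe}glin and J.-L. Waldspurger, \emph{La formule des traces locale tordue}, Mem. Amer. Math. Soc. 251 (2018), Part I.
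\bibitem[Ng\^o10]{Ngo10} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
\bibitem[Ren99]{Ren99} D. Renard, \emph{Endoscopy for $\mathrm{Mp}(2n,\R)$}, Amer. J. Math. 121 (1999).
\bibitem[Rog81]{Rog81} J. Rogawski, \emph{An application of the building to orbital integrals}, Compositio Math. 42 (1981).
\bibitem[SZ25]{SZ25} L. Shi and Y. Zhao, \emph{What are the extended pure inner forms of a cover?}, arXiv:2506.08696.
\bibitem[Shi73]{Shi73} G. Shimura, \emph{On modular forms of half integral weight}, Ann. of Math. 97 (1973).
\bibitem[Tho08]{Tho08} T. Thomas, \emph{The character of the Weil representation}, J. Lond. Math. Soc. 77 (2008).
\bibitem[Wal91]{Wal91} J.-L. Waldspurger, \emph{Correspondances de Shimura et quaternions}, Forum Math. 3 (1991).
\bibitem[Wal97]{Wal97} J.-L. Waldspurger, \emph{Le lemme fondamental implique le transfert}, Compositio Math. 105 (1997).
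\bibitem[Wei18]{Wei18} M. Weissman, \emph{$L$-groups and parameters for covering groups}, Ast\'erisque 398 (2018).
\end{thebibliography}

\end{document}
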